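\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\tr}{\operatorname{tr}}

\title{The angular discrepancy of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the angular discrepancy of the zeros of a random polynomial
of degree $n$ with independent, identically distributed coefficients.
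If the coefficient law is nondegenerate and has a finite moment of some
order greater than two, the largest deviation of the number of zeros in
a sector from its uniform share is $(2/\pi+o(1))\log n$ in probability.
This covers coefficients $\pm1$ and coefficients $0,1$, for which the
Erd\H{o}s--Tur\'an inequality gives $O(\sqrt{n\log n})$. We also find the
measure of the high points of the angular counting function and prove
a central limit theorem for the count in a fixed sector. The proof
writes the counting function as a sum of two radial windings and couples
them to independent Gaussian analytic functions in a strip. Its main
input is an exactly quadratic large deviation rate for the Gaussian
winding, which we derive from the determinantal structure of the zeros.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\xi_0,\xi_1,\ldots$ be independent copies of a nonconstant complex
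random variable with $\E|\xi_0|^p<\infty$ for some $p>2$, and form the
Kac polynomial
\[
 P_n(z)=\sum_{k=0}^n\xi_kz^k .
\]
Real coefficients, discrete laws and nonzero means are allowed. For an
arc $\Theta\subset\R/2\pi\Z$, let $Z_n(\Theta)$ count, with multiplicity,
the nonzero zeros of $P_n$ whose argument lies in $\Theta$. We study the
angular discrepancy
\[
 D_n=\sup_\Theta\left|Z_n(\Theta)-\frac{n|\Theta|}{2\pi}\right|.
\]

The inequality of Erd\H{o}s and Tur\'an \cite{ET} gives
$D_n=O(\sqrt{n\log n})$ for every polynomial with coefficients $\pm1$.
The inequality itself cannot be improved in order, and Shu and Wang
\cite{SW} found its best constant. For random coefficients, the arguments
of the zeros are asymptotically uniform in great generality
\cite{HN,IZ}. Pritsker and Sola \cite[Section~1.1]{PS} ask how fast this
convergence is. They bound the expected error in a sector by
$O(\sqrt{n\log n})$, assuming a density and a moment of some positive
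order, and Pritsker and Yeager \cite{PY} extend the bound to other
ensembles. These estimates pass through the Erd\H{o}s--Tur\'an inequality.
To our knowledge, the literature leaves the true size of $D_n$ open even
for Gaussian coefficients.

Theorem~\ref{thm:disc} settles this question under the moment assumption
above, with the exact constant. The constant does not depend on the
coefficient law.

\begin{theorem}[Sharp angular discrepancy]\label{thm:disc}
As $n\to\infty$,
\[
 \frac{D_n}{\log n}\longrightarrow\frac2\pi
 \qquad\hbox{in probability}.
\]
\end{theorem}

In particular, all but $o(2^n)$ of the polynomials of degree $n$ with
coefficients $\pm1$ have discrepancy $(2/\pi+o(1))\log n$.
The theorem follows from a description of the counting function.
Let $\theta_1,\ldots,\theta_{n'}$ be the arguments of the nonzero zeros.
The difference $n-n'$ counts the vanishing coefficients at the two ends
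of $P_n$, so it is bounded in probability. Let $((x))$ be the sawtooth
function, equal to $x-\lfloor x\rfloor-1/2$ for $x\notin\Z$ and to zero
for $x\in\Z$, and set
\[
 N_n(\theta)=-\sum_{j=1}^{n'}
   \left(\!\!\left(\frac{\theta-\theta_j}{2\pi}\right)\!\!\right).
\]
This periodic function has mean zero and slope $-n'/2\pi$, and it jumps
by one at each $\theta_j$. Hence
\begin{equation}\label{eq:osc}
 |D_n-(\sup N_n-\inf N_n)|\le n-n'.
\end{equation}

\begin{theorem}\label{thm:high}
Fix an arc $\Theta$ of positive length, a sign $\pm$, and
$\gamma\in(0,1)$. In probability,
\[
 \frac{\sup_\Theta(\pm N_n)}{\log n}\longrightarrow\frac1\pi,\qquad
 \frac{\log\Leb\{\theta\in\Theta:\pm N_n(\theta)\ge
        \frac\gamma\pi\log n\}}{\log n}\longrightarrow-\gamma^2.
\]
\end{theorem}

\begin{theorem}\label{thm:clt}
For distinct $\alpha_1,\ldots,\alpha_r\in(0,\pi)$,
\[
 \pi\sqrt{2/\log n}\;\bigl(N_n(\alpha_i)\bigr)_{i=1}^r
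 \Longrightarrow\mathcal N(0,I_r).
\]
For every compact arc $\Theta\subset(0,\pi)$ of positive length,
\[
 \frac{Z_n(\Theta)-n|\Theta|/2\pi}{\pi^{-1}\sqrt{\log n}}
 \Longrightarrow\mathcal N(0,1).
\]
\end{theorem}

The constants in Theorems~\ref{thm:disc} and~\ref{thm:high} come from
a limiting Gaussian field. Let $(g_k)$ be independent standard proper
complex Gaussian variables. On the strip $\mathbb S=\{|\Im s|<\pi/2\}$,
define
\begin{equation}\label{eq:G}
 G(s)=\frac1{\sqrt2\cosh(s/2)}\sum_{k\ge0}g_k\tanh^k(s/2),\qquad
 \E G(s)\overline{G(t)}=\frac1{2\cosh((s-\bar t)/2)}.
\end{equation}
Its law is invariant under real translations. Let $W(T)$ be the
increment of $\arg G$ along $[0,T]$. This variable is not Gaussian, but
its large deviations are those of a standard Brownian motion at time $T$.

\begin{theorem}\label{thm:ldp}
For every real $\lambda$,
\[
 \lim_{T\to\infty}\frac1T\log\E e^{\lambda W(T)}=\frac{\lambda^2}2.
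\]
Consequently $\Pp(\pm W(T)\ge xT)=\exp(-x^2T/2+o(T))$ for every $x>0$.
\end{theorem}

The constants above are also those of the eigenangles of a Haar unitary
matrix. Hughes, Keating and O'Connell \cite{HKO} and Wieand \cite{Wi}
prove the central limit theorem for that model. Arguin, Belius and
Bourgade \cite{ABB} find the leading order of the maximum of its counting
function, and the measure of the high points of its characteristic
polynomial, as predicted by Fyodorov, Hiary and Keating \cite{FHK}.
The analogy suggests a correction of order $\log\log n$ in
Theorem~\ref{thm:disc}; we do not prove this.

For Kac polynomials, Tao and Vu \cite{TV} and Michelen and Yakir
\cite{MY} prove local universality of the zeros. The radial counts behave
differently from the angular ones: Kawada \cite{Ka} shows, for random
signs and for a class of symmetric real laws, that the number of zeros
in the unit disk has variance of order $n$, with a constant depending on
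the fourth cumulant. Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} study
real zeros through a logarithmic time change and a strong approximation
by the real analogue of $G$. We use the same time change on every ray.

Buckley and Feldheim \cite{BF} compute the variance of stationary
Gaussian windings and prove their central limit theorem. Peres and
Vir\'ag \cite{PV} show that the zeros of the power series in
\eqref{eq:G} are determinantal. Zhu and Guo \cite[Lemma~7.3]{ZG} express
winding variances in a strip through the spectral representation of the
determinantal kernel. We use this representation, together with a link
between windings and linear statistics, at the level of exponential
moments.

\subsection*{Outline of the proofs}

Put $L=\log n$. Up to the factor $-2\pi$, the value $N_n(\theta)$ is the
increment of $\arg P_n$ along the ray of direction $\theta$. Inversion
splits it into two windings inside the disk, one for $P_n$ and one for
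the reversed polynomial. In the time $s$ defined by $|z|=\exp(-e^{-s})$,
each polynomial resembles $G$ for $0<s<L$. The two are nearly independent,
and rays at angular distance $e^{-a}$ decouple after time $a$.
Theorem~\ref{thm:ldp} thus gives probability $n^{-\gamma^2+o(1)}$ to a
total winding of $2\gamma L$. There are about $n$ distinguishable rays,
which leads to extreme windings $\pm2L$ and discrepancy $4L/2\pi$.

To prove Theorem~\ref{thm:ldp}, we compare $W(T)$ with its average over
parallel lines. The average is a difference of two integrals of
$\log|G|$ near the boundary of the strip, and Gaussian decoupling shows
that it is negligible. The remainder is a linear statistic of the zeros.
A Szeg\H{o} limit theorem gives its exponential moments, and we obtain
\[
 \lim_{T\to\infty}\frac1T\log\E e^{\lambda W(T)}
 =\lim_{R\to\infty}\frac1{2\pi}\int_{-R}^R
 \log\left(\frac k{\sinh\pi k}\cdot
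           \frac{\sinh\pi k+\sinh\pi\lambda}{k+\lambda}\right)dk .
\]
The integrand is a sum of two differences of translates, so the integral
can be evaluated.

The transfer to $P_n$ must be accurate on events of polynomially small
probability, although windings are discontinuous under perturbation.
We first bound all exponential moments of the winding on a set of
scales, uniformly in the direction. This allows us to discard a small
proportion of the scales. On the others, Zaitsev's coupling approximates
$P_n$ by copies of $G$. The approximation can alter the winding only
where $G$ nearly vanishes, and this happens at few scales. Rays close to
the real axis have a different Gaussian limit. We show that they wind at
rate at most $1/2$, whereas the extremal rays wind at rate one.
The upper bound in Theorem~\ref{thm:high} is then a first moment
estimate. The lower bound uses Kistler's multiscale second moment method
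\cite{Ki}, arranged as in \cite{ABB}.

Section~\ref{sec:setup} introduces the rescaled polynomial.
Section~\ref{sec:gauss} proves Theorem~\ref{thm:ldp}.
Section~\ref{sec:bounds} gives the uniform winding bounds, and
Section~\ref{sec:comparison} constructs the couplings.
Theorems~\ref{thm:disc}--\ref{thm:clt} are proved in
Section~\ref{sec:extremes}.

\section{The rescaled polynomial and radial windings}\label{sec:setup}

\subsection{Normalization and truncation}

After multiplying the coefficients by a constant, we may assume that
\[
 \mu=\E\xi_0,\qquad \E|\xi_0-\mu|^2=1,\qquad
 \tau=\E(\xi_0-\mu)^2\in[0,1].
\]
Fix $\beta\in(1/p,1/2)$ and put $k^*=\min(k,n-k)$. The event that
$|\xi_k|\le(R+k^*)^\beta$ for all $k\le n$ has probability
$1-O(R^{1-\beta p})$, uniformly in $n$. It therefore suffices to prove
Theorems~\ref{thm:disc}--\ref{thm:clt} conditionally on this event, for
each fixed large $R$. From now on $\Pp$ is the conditional law of the
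coefficients and $\Pp_0$ is the original law, so that $\Pp\le2\Pp_0$.
Under $\Pp$ the coefficients are still independent. Put
$\tilde\xi_k=\xi_k-\E\xi_k$ and
$c_0=\min\{\frac12-\beta,\ \beta(p-2),\ \beta(p-1)-\frac12\}\in(0,\frac12)$.
The moment assumption gives
\begin{equation}\label{eq:trunc}
\begin{gathered}
 |\tilde\xi_k|\le C(1+k^*)^{1/2-c_0},\qquad
 |\E\xi_k-\mu|\le C(1+k^*)^{-1/2-c_0},\\
 \bigl|\E|\tilde\xi_k|^2-1\bigr|+|\E\tilde\xi_k^2-\tau|
 \le C(1+k^*)^{-c_0}.
\end{gathered}
\end{equation}
Constants $c,C$ may depend on $R$ and on the coefficient law.

Write $L=\log n$, $\ell=\lfloor L\rfloor$, and
$|\theta|_*=\operatorname{dist}(\theta,2\pi\Z)$. Intervals of indices
consist of integers. An event holds \emph{with overwhelming probability}
if its complement has probability $O(n^{-A})$ for every $A$. Such bounds
are uniform in the deterministic angles and index sets involved.
We ignore the event $P_n\equiv0$, which is exponentially unlikely.

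\subsection{Windings along rays}

The increment of $\arg f$ along a segment means the integral of
$\Im(f'f^{-1}dz)$, with zeros on the segment omitted. Put $P^+=P_n$ and
$P^-(z)=\sum_k\bar\xi_{n-k}z^k$. The coefficients of $P^-$ satisfy the
same assumptions, with mean $\bar\mu$. For $\sigma\in\{+,-\}$, let
$\Delta^\sigma(\theta)$ be the increment of
$\arg P^\sigma(re^{\ii\theta})$ over $0<r<1$.
Along the whole ray $r>0$, a linear factor whose zero has argument
$\theta_j$ changes its argument by $2\pi(((\theta-\theta_j)/2\pi))$.
Since $P_n(re^{\ii\theta})=r^ne^{\ii n\theta}
\overline{P^-(e^{\ii\theta}/r)}$, it follows that
\begin{equation}\label{eq:identity}
 -2\pi N_n(\theta)=\Delta(\theta):=\Delta^+(\theta)+\Delta^-(\theta).
\end{equation}

For $0\le j\le\ell$, define
\[
 F^\sigma_{\theta,j}(\zeta)
 =e^{-j/2}P^\sigma\bigl(\exp(\ii\theta-e^{-j}\zeta)\bigr).
\]
We omit $\sigma$ and $\theta$ when they are fixed. Put $\Gamma=[1/e,1]$
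and $\D_\rho=\{|\zeta-1|\le\rho\}$, and set
\[
 \omega(f)=-\int_{1/e}^1\Im\frac{f'}f\,d\zeta,\qquad
 M(f)=\max_{\D_{0.8}}|f|,\qquad m(f)=\max_\Gamma|f|,\qquad
 u(f)=\log\frac{M(f)}{m(f)}.
\]
At the last scale $j=\ell$, we instead integrate over $[0,1]$ in $\omega$
and use $\D_2$ in $M$. For $J\subset[0,\ell]$, write
$\Delta^\sigma(\theta,J)=\sum_{j\in J}\omega(F^\sigma_{\theta,j})$.
Let $\Delta^\sigma_{\rm in}(\theta,t)$ be the increment over
$0<r<\exp(-e^{-t})$. For integers $0\le t\le\ell$,
\[
 \Delta^\sigma(\theta)
 =\Delta^\sigma_{\rm in}(\theta,t)+\Delta^\sigma(\theta,[t,\ell]).
\]

The next lemma is a form of the classical Jensen--Backlund estimate.

\begin{lemma}\label{lem:variation}
Let $K$ be a compact subset of an open disk $U$. For every bounded
analytic $f$ on $U$, every $\zeta_0\in K$ and every segment
$\Gamma'\subset K$,
\[
 \int_{\Gamma'}\bigl|\Im(f'f^{-1}d\zeta)\bigr|
 \le C_{U,K}\log\frac{\sup_U|f|}{|f(\zeta_0)|}.
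\]
\end{lemma}

\begin{proof}
Assume that $U$ is the unit disk, $\sup_U|f|=1$, and
$K\subset\{|\zeta|<\rho\}$ with $\rho<1$. Put $x=-\log|f(\zeta_0)|$.
Write $f=Bg$, where $B$ is the Blaschke product formed from the zeros in
$|\zeta|\le\rho$. Then $|g|\le1$. Each factor of $B$ has modulus at most
$e^{-c}$ at $\zeta_0$, so there are at most $x/c$ factors. Each one
contributes at most $2\pi$ to the integral. The function $-\log|g|$ is
nonnegative and harmonic in $|\zeta|<\rho$, and is at most $x$ at
$\zeta_0$. Harnack's inequality gives $|g'/g|\le Cx$ on $K$.
\end{proof}

Put $u_{\theta,j}=u(F_{\theta,j})$. The lemma gives
$|\omega(F_{\theta,j})|\le Cu_{\theta,j}$. Since
\begin{equation}\label{eq:shift}
 F_{\theta',j}(\zeta)=F_{\theta,j}(\zeta-\ii e^j(\theta'-\theta)),
\end{equation}
it also gives $|\omega(F_{\theta',j})|\le Cu_{\theta,j}$ whenever
$j<\ell$ and $e^j|\theta'-\theta|\le1/20$.

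\subsection{The mean and the centered part}

Put $b_j(k)=e^{-j/2}\exp(-ke^{-j}/10)$. For $k\le n$, the factor
multiplying the $k$th coefficient in $F_j(\zeta)$ is at most $Cb_j(k)$ in
modulus. This holds on $\D_{0.9}$ if $j<\ell$ and on $\D_3$ if $j=\ell$.
Direct summation gives, for $0<t<1$ and $j\le\ell$,
\begin{equation}\label{eq:weights}
\begin{gathered}
 \sum_{j\ge0}b_j(k)\le C(1+k)^{-1/2},\qquad
 \sum_{k\ge0}b_j(k)b_{j'}(k)\le Ce^{-|j-j'|/2},\\
 \sum_{k\le n}(1+k^*)^{-t}\exp(-ke^{-j}/10)\le C_te^{(1-t)j}.
\end{gathered}
\end{equation}
Let $X_j=F_j-\E F_j$, and let $H_j$ be obtained from $F_j$ by replacing
every $\xi_k$ by $\mu$. By \eqref{eq:trunc} and \eqref{eq:weights},
\begin{equation}\label{eq:decomp}
 M(F_j-H_j-X_j)\le Ce^{-c_0j}.
\end{equation}
Up to a constant factor, $H_j$ is $(1-z^{n+1})/(1-z)$ at
$z=\exp(\ii\theta-e^{-j}\zeta)$. On $\Gamma$ we have
$|z^{n+1}|\le e^{-1/e}$. Hence
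\begin{equation}\label{eq:mean}
 \min_\Gamma|H_{\theta,j}|\asymp M(H_{\theta,j})
 \asymp\frac{|\mu|e^{-j/2}}{e^{-j}+|\theta|_*}.
\end{equation}
For the upper bound when $j=\ell$ and $|\theta|_*\le10e^{-\ell}$, estimate
the geometric sum by $Cn$.

\section{Exponential moments of the Gaussian winding}\label{sec:gauss}

We begin with a local estimate.

\begin{lemma}\label{lem:local}
Let $K\subset\mathbb S$ be an infinite compact set. Then $\max_K|G|$ has
a Gaussian tail and finite negative moments of every order. The total
variation of $\arg G$ on a fixed compact horizontal or vertical segment
has all exponential moments.
\end{lemma}

\begin{proof}
The tail bound holds for every continuous Gaussian field on a compact
set. By \eqref{eq:G}, the values at $q$ distinct points have a bounded
joint density. Hence $\Pp(\max_K|G|\le\epsilon)\le C_q\epsilon^{2q}$ for
every $q$. The last assertion follows from Lemma~\ref{lem:variation} and
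H\"older's inequality, after subdividing the segment.
\end{proof}

\subsection{Linear statistics of the zeros}

The map $s\mapsto\tanh(s/2)$ sends $\mathbb S$ conformally onto the unit
disk. By \cite[Theorem~1]{PV}, the zeros of $G$ therefore form the
determinantal process whose kernel, relative to area measure, is the
Bergman kernel of the strip,
\[
 B(s,t)=\frac1{4\pi\cosh^2((s-\bar t)/2)}
 =\frac1{2\pi}\int_\R e^{\ii k(s-\bar t)}\frac k{\sinh\pi k}\,dk.
\]
As in \cite[Lemma~7.3]{ZG}, this formula associates to each frequency
the probability measure
\[
 d\nu_k(y)=\frac k{\sinh\pi k}e^{-2ky}\,dy,\qquad |y|<\pi/2.
\]
The following limit theorem is of Szeg\H{o} type; compare \cite{ST}.

\begin{lemma}\label{lem:szego}
Let $g$ be a bounded measurable real function with compact support in
$(-\pi/2,\pi/2)$. Let $Z_T(g)$ be the sum of $g(\Im s)$ over the zeros
of $G$ with $0<\Re s<T$. Then
\[
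 \lim_{T\to\infty}\frac1T\log\E e^{Z_T(g)}
 =\frac1{2\pi}\int_\R\log\nu_k(e^g)\,dk.
\]
\end{lemma}

\begin{proof}
Put $\psi=e^g-1$. Let $A_T$ be the compression to the Bergman space of
multiplication by $\psi(\Im s)\mathbf1_{(0,T)}(\Re s)$. It is
self-adjoint, has trace norm $O(T)$, and has spectrum in the interval
$[\inf\psi,\sup\psi]\subset(-1,\infty)$. The determinantal formula gives
$\log\E e^{Z_T(g)}=\tr\log(1+A_T)$.

Write $\tr A_T^q$ as the integral of a cyclic product of kernels. On the
support of $\psi$, the kernel decays exponentially in the horizontal
distance. After division by $T$, we may therefore fix one horizontal
variable and let the others range over $\R$. The horizontal Fourier
transform of $B$ then gives
\[
 \frac1T\tr A_T^q\longrightarrow\frac1{2\pi}\int_\R\nu_k(\psi)^q\,dk,
 \qquad q\ge1.
\]
Approximate $x^{-1}\log(1+x)$ uniformly by polynomials on the spectral
interval. The errors are controlled by the trace norm of $A_T$ and by
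$\int\nu_k(|\psi|)\,dk<\infty$.
\end{proof}

\subsection{Logarithmic averages near the boundary}

Put $\Phi_T(y)=\int_0^T\log|G(x+\ii y)|\,dx$. We use the following case of
an inequality of Chen, Dafnis and Paouris \cite[Theorem~1(i)]{CDP}.
If $(Y_1,\ldots,Y_q)$ is a centered Gaussian family of vectors whose
covariance matrix is at most $\rho$ times its block diagonal, then
$\E\prod f_i(Y_i)\le\prod(\E f_i(Y_i)^\rho)^{1/\rho}$ for all nonnegative
measurable $f_i$.

\begin{lemma}\label{lem:boundary}
Fix $\lambda\in\R$ and put $\epsilon=\cos y$. If $\epsilon$ is
sufficiently small and $T\ge1$, then
\[
 \log\E\exp\bigl(\lambda(\Phi_T(y)-\E\Phi_T(y))\bigr)
 \le C\lambda^2T\epsilon\log(2/\epsilon).
\]
\end{lemma}

\begin{proof}
Put $q=\lceil T/\epsilon\rceil$, $d=T/q\in[\epsilon/2,\epsilon]$, and
$Y(x)=\log|G(x+\ii y)|-\E\log|G(x+\ii y)|$. The centered integral is the
average over $0<x<d$ of $d\sum_{0\le i<q}Y(x+id)$. At horizontal distance
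$x$, the correlation of $G$ has modulus
$\epsilon(\epsilon^2+\sinh^2(x/2))^{-1/2}$. On a lattice of spacing $d$,
the absolute row sums of the correlation matrix are thus at most
$\rho=C\log(2/\epsilon)$. Jensen's inequality and the decoupling
inequality bound the exponential moment by
$(\E e^{\rho\lambda dY(0)})^{q/\rho}$. The variable $Y(0)$ is the centered
log modulus of a standard complex Gaussian, so
$\E e^{tY(0)}\le e^{Ct^2}$ for $|t|\le1$. This proves the lemma when
$\rho|\lambda|\epsilon\le1$.
\end{proof}

\subsection{Proof of the large deviation formula}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Fix $0<h<\pi/2$. Let $W_y$ be the increment of $\arg G$ along
$[0,T]+\ii y$, and let $V_T$ be the total variation of $\arg G$ on the
two segments $\ii[-h,h]$ and $T+\ii[-h,h]$. Apply the argument principle
to the rectangle between heights $0$ and $y$. Up to an error at most
$V_T$, it shows that $W(T)-W_y$ is $2\pi\operatorname{sgn}(y)$ times the
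number of zeros in the rectangle. The Cauchy--Riemann equations give
$\int_{-h}^hW_y\,dy=\Phi_T(-h)-\Phi_T(h)$. Averaging over $|y|<h$, we get
\[
 W(T)=Z_T(g_h)+\frac{\Phi_T(-h)-\Phi_T(h)}{2h}+O(V_T),\qquad
 g_h(y)=\frac\pi h\operatorname{sgn}(y)(h-|y|)_+ .
\]
The variables $\Phi_T(\pm h)$ have equal means. By Lemma~\ref{lem:local}
and stationarity, each exponential moment of $V_T$ is bounded in $T$.
Lemma~\ref{lem:boundary} and H\"older's inequality now give, for every
real $t$,
\begin{equation}\label{eq:remainder}
 \limsup_{h\uparrow\pi/2}\ \limsup_{T\to\infty}
 \frac1T\log\E e^{t(W(T)-Z_T(g_h))}\le0.
\end{equation}

Let $\Lambda_h(\lambda)$ be the limit in Lemma~\ref{lem:szego} for the
function $\lambda g_h$. As $h\uparrow\pi/2$, the functions $g_h$ tend to
$g(y)=\operatorname{sgn}(y)(\pi-2|y|)$, and $|g_h|\le|g|$. The term
$\nu_k(g_h)$ is odd in $k$, and
\[
 0\le\log\nu_k(e^{\lambda g_h})-\lambda\nu_k(g_h)
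 \le C_\lambda\nu_k(g^2)\le\frac{C_\lambda'}{1+k^2}.
\]
Dominated convergence therefore gives
\[
 \lim_{h\uparrow\pi/2}\Lambda_h(\lambda)
 =\lim_{R\to\infty}\frac1{2\pi}\int_{-R}^R\log\nu_k(e^{\lambda g})\,dk.
\]
Integrating separately over positive and negative $y$, we find
\[
 \nu_k(e^{\lambda g})
 =\frac k{\sinh\pi k}\cdot\frac{\sinh\pi k+\sinh\pi\lambda}{k+\lambda}
 =\exp\{\phi_1(k+\lambda)-\phi_1(k)+\phi_2(k-\lambda)-\phi_2(k)\},
\]
where $\phi_1(k)=\log(k^{-1}\sinh(\pi k/2))$ and
$\phi_2(k)=\log\cosh(\pi k/2)$. Both functions are even, and their
derivatives tend to $\pi/2$ at $+\infty$. For either one,
\[
 \int_{-R}^R\{\phi(k\pm\lambda)-\phi(k)\}\,dk
 =\int_0^{\pm\lambda}\{\phi(R+t)-\phi(R-t)\}\,dt
 \longrightarrow\frac{\pi\lambda^2}2.
\]
Thus $\Lambda_h(\lambda)\to\lambda^2/2$.

Fix $q>1$. Apply H\"older's inequality with exponent $q$ to
$e^{\lambda W}=e^{\lambda Z_T}e^{\lambda(W-Z_T)}$ and to
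$e^{\lambda Z_T/q}=e^{\lambda W/q}e^{\lambda(Z_T-W)/q}$. By
\eqref{eq:remainder}, every limit point of
$T^{-1}\log\E e^{\lambda W(T)}$ lies between $\lambda^2/(2q)$ and
$q\lambda^2/2$. Now let $q\downarrow1$. The tail asymptotic follows from
the G\"artner--Ellis theorem.
\end{proof}

\section{Uniform bounds for the polynomial winding}\label{sec:bounds}

\subsection{Exponential moments on a set of scales}

\begin{proposition}\label{prop:moments}
For every $\lambda>0$ there are $C_\lambda,S_\lambda\ge1$ such that, for
all $n,\sigma,\theta$, all $S\ge S_\lambda$ and all $J\subset[S,\ell]$,
\[
 \E\exp\Bigl(\lambda\sum_{j\in J}\min(u_{\theta,j},S/4)\Bigr)
 \le C_\lambda^{|J|}.
\]
Moreover, for every $J\subset[0,\ell]$,
\begin{equation}\label{eq:sup}
 \E\exp\sum_{j\in J}M(X_j)\le C^{|J|}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{The upper bound for the modulus.}
Cauchy's formula bounds $M(X_j)$ by a constant times the average of
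$|X_j|$ over $\partial\D_{0.9}$, or over $\partial\D_3$ if $j=\ell$.
Apply Jensen's inequality in the angular variable, and use
$|x|\le\sqrt2\max_{\varepsilon^4=1}\Re(\varepsilon x)$ at each scale.
The left side of \eqref{eq:sup} is then at most $4^{|J|}$ times a supremum
of expressions
\[
 \E\exp\Re\sum_kd_k\tilde\xi_k,\qquad |d_k|\le C\sum_{j\in J}b_j(k).
\]
By \eqref{eq:trunc} and \eqref{eq:weights}, we have
$|d_k\tilde\xi_k|\le C$ and $\sum_k|d_k|^2\le C|J|$. Each independent
factor thus has expectation at most $e^{C|d_k|^2}$, which proves
\eqref{eq:sup}.

Equations \eqref{eq:decomp} and \eqref{eq:mean} give
$M(F_j)\le C(m(F_j)+M(X_j)+1)$. Hence
\[
 \min(u_{\theta,j},S/4)\le C+\log(1+M(X_j))+y_j,\qquad
 y_j=\min\{\log^+(1/m(F_j)),S/4\}.
\]
By \eqref{eq:sup} and Cauchy--Schwarz, it remains to prove that
$\E\exp(2\lambda\sum_Jy_j)\le C^{|J|}$. In the rest of the proof,
constants may depend on $\lambda$. We take $\sigma=+$; the other case is
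identical.

\medskip\noindent\emph{Nearly disjoint linear forms.}
Fix an integer $q>2\lambda$. Choose continuous functions
$\phi^0_1,\ldots,\phi^0_q\ge0$ with disjoint supports in $(1/e,1)$, each
equal to one on an interval of length $\rho>0$. For $S_\lambda$ large,
\begin{equation}\label{eq:thick}
 e^{-j}\sum_{k\le n}\cos^2(k\theta)\,\phi^0_v(ke^{-j})^2\ge c_q>0,
 \qquad j\in J,\quad 1\le v\le q.
\end{equation}
To see this, put $\vartheta=\operatorname{dist}(\theta,\pi\Z)$ and keep
the $Q\sim\rho e^j$ consecutive terms where $\phi_v^0=1$. If
$e^j\vartheta\le1$, then $\cos^2(k\theta)\ge\cos^21$ for all of them.
Otherwise $Q\vartheta\ge\rho/2$, and the mean of $\cos^2(k\theta)$ over
these terms is at least
$\frac12(1-|\sin Q\vartheta|/(Q\sin\vartheta))\ge c_\rho$.

The functions $e^{-x(\zeta-1/10)}$, $\zeta\in\Gamma$, span a dense
subspace of $C_0[0,\infty)$. Indeed, a finite measure whose Laplace
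transform vanishes on an interval is zero. For any $\epsilon>0$, we can
therefore choose finite real linear combinations $\phi_v$ of the
functions $e^{-x\zeta}$, $\zeta\in\Gamma$, such that
$|\phi_v(x)-\phi^0_v(x)|\le\epsilon e^{-x/10}$ for $x\ge0$. The variables
\[
 Y_{j,v}=\Re\sum_{k\le n}\xi_ke^{\ii k\theta}e^{-j/2}\phi_v(ke^{-j})
\]
are real parts of fixed linear combinations of values of $F_j$ on
$\Gamma$. Thus $|Y_{j,v}|\le C'm(F_j)$. For a real vector $t=(t_{j,v})$,
write
\[
 \langle t,Y\rangle=\sum_k\Re(d_ke^{\ii k\theta}\xi_k),\qquad
 d_k=\sum_{j,v}t_{j,v}e^{-j/2}\phi_v(ke^{-j}).
\]
The sequences $k\mapsto\phi^0_v(ke^{-j})$ have disjoint supports.
By \eqref{eq:thick} and the second bound in \eqref{eq:weights},
\[
 \Bigl(\sum_k\cos^2(k\theta)d_k^2\Bigr)^{1/2}
 \ge(\sqrt{c_q}-C\sqrt q\,\epsilon)|t|\ge c|t|,
\]
once $\epsilon$ is fixed sufficiently small. Also
$|d_k|\le C\|t\|_\infty e^{-S/2}$.

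\medskip\noindent\emph{The small-ball bound.}
Under $\Pp_0$, either $\xi_0-\mu$ is real or its real covariance matrix
is nonsingular. In both cases
$|\E_0e^{\ii\Re(d\xi_0)}|\le e^{-c(\Re d)^2}$ for small complex $d$.
Increasing $S_\lambda$, we obtain
\[
 |\E_0e^{\ii\langle t,Y\rangle}|\le e^{-c|t|^2},
 \qquad \|t\|_\infty\le e^{S/4}.
\]
We now use Esseen's smoothing argument. Choose an integrable $\chi\ge0$
with $\chi\ge1$ on $[-C',C']$ and Fourier transform supported in
$[-1,1]$. For $0\le h_j\le S/4$, Fourier inversion gives
\[
 \Pp\bigl(m(F_j)\le e^{-h_j}\hbox{ for all }j\in J\bigr)
 \le2\,\E_0\prod_{j,v}\chi(e^{h_j}Y_{j,v})
 \le\prod_{j\in J}Ce^{-qh_j}.
\]
The same bound holds for each subset of $J$. Applying it to the indices
with $h_j\ge1$, we see that the integer parts of the $y_j$ equal given
values $h_j$ with probability at most $\prod_JCe^{-qh_j}$. Since
$q>2\lambda$, summation over these values completes the proof.
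\end{proof}

For $\lambda,\lambda'>0$, large $S$ and $J\subset[S,\ell]$, Markov's
inequality now gives
\begin{equation}\label{eq:tail}
 \Pp\Bigl(\sum_{j\in J}u_{\theta,j}>x\Bigr)
 \le C_\lambda^{|J|}e^{-\lambda x}+|J|C_{\lambda'}e^{-\lambda'S/4}.
\end{equation}
The second term bounds the probability that some $u_{\theta,j}$ exceeds
$S/4$.

\subsection{Discarding scales}

\begin{corollary}\label{cor:discard}
\textup{(a)} For all $\kappa,A>0$ there is $\delta>0$ with the following
property. For each fixed $\eta>0$ and all large $n$,
\[
 \Pp\bigl(|\Delta^\sigma(\theta,J)|>\kappa L\bigr)\le n^{-A}
\]
whenever $J\subset[\eta L,\ell]$ and $|J|\le\delta L$.

\textup{(b)} There is a constant $C_*$ such that, for integers
$t_n\to\infty$ with $t_n\le L/3$,
\[
 \Pp\Bigl(\sup_\theta|\Delta^\sigma_{\rm in}(\theta,t_n)|>C_*t_n\Bigr)
 \longrightarrow0.
\]
\end{corollary}

\begin{proof}
For (a), use \eqref{eq:tail} with $S=\eta L$ and $x=c\kappa L$. Choose
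$\lambda$ in terms of $\kappa$ and $A$, then $\delta$ in terms of
$\lambda$, and finally $\lambda'$ in terms of $\eta$ and $A$.

For (b), let $S\le t_n$ be a large power of two and put $J=[S,2S)$.
Taking $\lambda=1$ and $\lambda'=16$ in \eqref{eq:tail}, we find that
$\sum_Ju_{\theta,j}\le CS$ outside an event of probability $O(e^{-3S})$.
Take a union bound over $O(e^{2S})$ equally spaced angles and use the
estimate following \eqref{eq:shift}. Outside an event of probability
$O(e^{-S})$, we get $\sum_J|\omega(F_{\theta,j})|\le CS$ for every
$\theta$. Summing over the powers of two from a fixed $S_1$ to $t_n$
bounds the contribution of $[S_1,t_n)$ by $Ct_n$, with failure probability
$O(e^{-S_1})$.

It remains to treat $\Delta_{\rm in}^\sigma(\theta,S_1)$. On each smaller
disk centered at zero, $|P^\sigma|$ is bounded by a constant, by the
truncation. On $|z|=1/2$, its maximum is at least $2^{-k}$ times the
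modulus of its $k$th coefficient, for every $k$. Lemma~\ref{lem:variation}
thus shows that $\sup_\theta|\Delta_{\rm in}^\sigma(\theta,S_1)|$ is
bounded in probability. Let $n\to\infty$ and then $S_1\to\infty$.
\end{proof}

\section{Comparison with independent Gaussian fields}\label{sec:comparison}

Throughout this section, $S\ge L^{1/4}$ and all scales lie in $[S,L-S]$.

\subsection{Covariances and coupling}

Let $\zeta,\zeta'\in\D_{0.9}$, and put $w=e^{-j}\zeta$ and
$w'=e^{-j'}\zeta'$. Summing geometric series and using \eqref{eq:trunc}
and \eqref{eq:weights}, we obtain
\begin{equation}\label{eq:cov}
\begin{aligned}
 \E X^\sigma_{\theta,j}(\zeta)\overline{X^\sigma_{\theta',j'}(\zeta')}
 &=\frac{e^{-(j+j')/2}}{1-\exp(\ii(\theta-\theta')-w-\bar w')}
   +O(e^{-c_0S}),\\
 \E X^\sigma_{\theta,j}(\zeta)X^\sigma_{\theta',j'}(\zeta')
 &=\frac{\tau e^{-(j+j')/2}}{1-\exp(\ii(\theta+\theta')-w-w')}
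   +O(e^{-c_0S}).
\end{aligned}
\end{equation}
For opposite signs $\sigma$, both expectations are at most
$C\sum_kb_j(k)b_{j'}(n-k)\le Cn\exp(-e^S/10)$, which is $O(e^{-S})$.
If $\varphi=\theta\mp\theta'$ is the angle in one of the denominators,
that denominator has modulus at least $c(e^{-j}+e^{-j'}+|\varphi|_*)$.
The corresponding fraction is therefore at most
\begin{equation}\label{eq:decay}
 C\min\bigl\{e^{-|j-j'|/2},\ (e^{\max(j,j')}|\varphi|_*)^{-1/2}\bigr\}.
\end{equation}
For $\theta=\theta'$, the first fraction equals
$e^{-(j+j')/2}/(w+\bar w')+O(e^{-S})$. Its main term is the covariance of
the functions
\[
 G_j(\zeta)=\zeta^{-1/2}G(j-\log\zeta).
\]
For an interval $I$, the sum $\sum_{j\in I}\omega(G_j)$ has the law of
$W(|I|)$.

We use Zaitsev's theorem \cite{Za} in the form stated in
\cite[(1.1)]{BM}. Let $U$ be a sum of independent centered vectors in
$\R^d$, each of norm at most $b$. For each $\delta>0$, it can be coupled
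to a centered Gaussian vector $U'$ with the same covariance so that
\begin{equation}\label{eq:zaitsev}
 \Pp(|U-U'|>\delta)\le Cd^2\exp\bigl(-c\delta/(d^2b)\bigr),
\end{equation}
with absolute constants.

\begin{lemma}\label{lem:coupling}
Let $(X_i)$ be a family of $O(L)$ functions of the form
$X^\sigma_{\theta,j}$. Let $(Y_i)$ be a centered jointly Gaussian family
of functions analytic near $\D_{0.9}$. Suppose that the covariances of the
two families, with and without complex conjugation, differ by
$O(e^{-c_1S})$ on $\D_{0.9}^2$, where $c_1>0$. There is a coupling such
that $\max_iM(X_i-Y_i)\le e^{-c_2S}$ with overwhelming probability. Here
$c_2>0$ depends only on $c_0$ and $c_1$.
\end{lemma}

\begin{proof}
Expand each function in powers of $(\zeta-1)/0.9$. The coefficients are
Fourier coefficients on $\partial\D_{0.9}$ and have bounded second
moments. The terms of degree at least $L^2$ therefore have expected
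maximum $O((8/9)^{L^2})$ on $\D_{0.8}$. By Markov's inequality, they are
at most $1/n$ with overwhelming probability.

The real and imaginary parts of the other coefficients of the $X_i$ form
a vector of dimension $d=O(L^3)$. It is a sum over $k$ of independent
centered vectors of norm at most $C\sqrt d\,e^{-c_0S}$, because
$|\tilde\xi_k|b_j(k)\le Ce^{-c_0j}$, and likewise for the reversed
coefficients. Apply \eqref{eq:zaitsev} with $\delta=e^{-c_0S/2}$. Since
$S\ge L^{1/4}$, the approximation holds with overwhelming probability.

The covariance matrix $\Sigma$ of this vector and the matrix $\Sigma'$ for
the $Y_i$ satisfy $\|\Sigma-\Sigma'\|\le Cde^{-c_1S}$. Couple the two
Gaussian vectors as $\Sigma^{1/2}U''$ and $\Sigma'^{1/2}U''$, with $U''$
standard Gaussian. We have
$\|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}$, and
$|U''|\le L^2$ with overwhelming probability. Gluing the couplings proves
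the lemma, since powers of $L$ are $e^{o(S)}$.
\end{proof}

\subsection{Stability of the winding}

A \emph{piece} is a triple $(\sigma,\theta,I)$, where $I\subset[S,L-S]$
is an interval. Call a family of pieces \emph{separated} if the following
two conditions hold.
\begin{enumerate}
\item For each piece and each $j\in I$, we have
$e^j|2\theta|_*\ge e^{S/2}$ and $M(H^\sigma_{\theta,j})\le e^{-S/4}$.
\item For distinct pieces $(\sigma,\theta,I)$ and $(\sigma,\theta',I')$
with the same sign, and all $j\in I$, $j'\in I'$, either $|j-j'|\ge S/2$
or $e^{\max(j,j')}|\theta\pm\theta'|_*\ge e^{S/2}$ for both choices of
$\pm$.
\end{enumerate}
Consider a separated family $(\sigma_i,\theta_i,I_i)$ of bounded size.
By \eqref{eq:cov}, \eqref{eq:decay}, Lemma~\ref{lem:coupling} and
\eqref{eq:decomp}, it can be coupled to independent copies $G^{(i)}$ of
$G$ so that, with overwhelming probability,
\begin{equation}\label{eq:close}
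 M\bigl(F^{\sigma_i}_{\theta_i,j}-G^{(i)}_j\bigr)\le\epsilon^4,\qquad
 M\bigl(G^{(i)}_j\bigr)\le L,\qquad j\in I_i.
\end{equation}
Here $\epsilon=e^{-c_3S}$, and $c_3>0$ depends only on $c_0$. The second
bound follows from Lemma~\ref{lem:local}. Define the regularized winding
\[
 \tilde\omega(f)=-\int_{1/e}^1\frac{\Im(f'\bar f)}{|f|^2+\epsilon^2}\,d\zeta.
\]
Write $\Delta_i=\Delta^{\sigma_i}(\theta_i,I_i)$ and
$W_i=\sum_{j\in I_i}\omega(G_j^{(i)})$. A tilde on these sums means that
$\omega$ is replaced by $\tilde\omega$.

\begin{proposition}\label{prop:stable}
In this coupling, the following statements hold for each $i$.
\begin{enumerate}
\item[(a)] With overwhelming probability,
$|\widetilde\Delta_i-\widetilde W_i|\le\epsilon$.
\item[(b)] If $S\ge\eta L$ for a fixed $\eta>0$, then for every $\kappa>0$,
with overwhelming probability,
\[
 |\Delta_i-\widetilde\Delta_i|+|W_i-\widetilde W_i|\le\kappa L.
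\]
\item[(c)] The difference $\Delta_i-W_i$ tends to zero in probability.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the index $i$ and work on the event \eqref{eq:close}. The map
$z\mapsto\bar z/(|z|^2+\epsilon^2)$ is bounded by $1/\epsilon$ and has
Lipschitz constant $O(\epsilon^{-2})$. Cauchy's estimates thus give
$|\tilde\omega(F_j)-\tilde\omega(G_j)|\le CL\epsilon^2$. Summing over $j$
proves (a).

By Lemma~\ref{lem:variation},
\begin{equation}\label{eq:regularize}
 |\omega(f)-\tilde\omega(f)|
 \le Cu(f)\min\Bigl\{1,\ \epsilon^2/\min_\Gamma|f|^2\Bigr\}.
\end{equation}
Call $j$ \emph{bad} if $\min_\Gamma|G_j|\le2\sqrt\epsilon$. At any other
scale, both $F_j$ and $G_j$ have modulus at least $\sqrt\epsilon$ on
$\Gamma$, and $u(F_j),u(G_j)\le CL$. These scales contribute
$O(L^2\epsilon)=o(1)$ in total.

Cover $\Gamma$ by a grid of spacing $\sqrt\epsilon/L$. Since
$|G_j'|\le CL$ on $\Gamma$, each bad scale has a grid point where
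$|G_j|\le C\sqrt\epsilon$. Among $10q$ bad scales, we can choose $q$ whose
mutual distances are at least ten. The correlation matrix of the
corresponding values of $G$ has off-diagonal row sums less than $1/2$.
For given grid points, all $q$ values are therefore this small with
probability at most $(C\epsilon)^q$. A union bound over scales and grid
points shows that there are $10q$ or more bad scales with probability at
most $(CL^2\sqrt\epsilon)^q$. Similarly, a bad scale exists with
probability $O(L^2\sqrt\epsilon)=o(1)$. This proves (c).

For (b), fix $A$ and choose $q$ so that
$(CL^2\sqrt\epsilon)^q=O(n^{-A})$. For every $\kappa'>0$,
Lemma~\ref{lem:local} and \eqref{eq:tail} give
$u(G_j),u(F_j)\le\kappa'L$ with overwhelming probability. By
\eqref{eq:regularize}, the bad scales contribute at most $Cq\kappa'L$.
Choose $\kappa'$ small in terms of $\kappa/q$.
\end{proof}

\subsection{Rays near the real axis}

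\begin{lemma}\label{lem:real}
Fix $\eta,\kappa>0$ and suppose that $S\ge\eta L$. Let
$\theta_0\in\{0,\pi\}$, with $\theta_0=\pi$ if $\mu\ne0$. With probability
tending to one,
\[
 |\Delta^\sigma(\theta,I)|\le|I|/2+\kappa L
\]
simultaneously for all $\theta$ and all intervals $I\subset[S,L-S]$ such
that $e^{\max I}|\theta-\theta_0|_*\le e^{-S}$.
\end{lemma}

\begin{proof}
Let $G^1,G^2$ be independent versions of the series \eqref{eq:G} with
real standard Gaussian coefficients. Put
\[
 Y=\sqrt{(1+\tau)/2}\;G^1+\ii\sqrt{(1-\tau)/2}\;G^2,\qquad
 Y_j(\zeta)=\zeta^{-1/2}Y(j-\log\zeta).
\]
By \eqref{eq:cov}, Lemma~\ref{lem:coupling} applies to $(X_{\theta_0,j})$
and $(Y_j)$. The mean $H_{\theta_0,j}$ is $O(e^{-S/2})$, and $M(Y_j)\le L$
for all $j\le L$ with overwhelming probability. On the real line, set
\[
 g(s)=\Re Y(s),\qquad
 h_\theta(s)=e^{-s/2}\Re P^\sigma\bigl(\exp(\ii\theta-e^{-s})\bigr).
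\]
For $j\le s\le j+1$ and $\zeta=e^{j-s}$, we have
$h_\theta(s)=\sqrt\zeta\,\Re F_{\theta,j}(\zeta)$. By \eqref{eq:shift} and
Cauchy's estimates, there is $c>0$ such that, with probability tending to
one,
\[
 |h_\theta-g|+|h_\theta'-g'|\le n^{-2c}
 \quad\hbox{on }\hat I=[\min I,\max I+1]\subset\R
\]
for all the stated $\theta$ and $I$.

The real process $g$ is stationary with correlation $1/\cosh(s/2)$.
With probability tending to one, $|g'|+|g''|\le L$ on $[0,L]$. The pair
$(g(s),g'(s))$ has a bounded density. A union bound over a grid of spacing
$n^{-c}/L$ then shows that $|g|+|g'|\ge n^{-c}$ on $[0,L]$, with
probability tending to one.

All zeros of $h_\theta$ in $\hat I$ lie in $\{|g|<n^{-c}/2\}$. On each
component of this set, both $g$ and $h_\theta$ are strictly monotone.
Each component that avoids the endpoints of $\hat I$ contains a zero of
$g$. Hence $h_\theta$ has at most two more zeros in $\hat I$ than $g$.
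The Kac--Rice formula gives $g$ the zero density $1/(2\pi)$, and $g$ is
ergodic because its correlation tends to zero. By the ergodic theorem,
the number of its zeros in $\hat I$ is $|I|/(2\pi)+o(L)$ in probability,
uniformly in $I$. Finally, the argument of $P^\sigma$ changes by at most
$\pi$ on each interval where its real part has no zero.
\end{proof}

\section{Extremes and fluctuations of the counting function}
\label{sec:extremes}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Fix $0<\gamma\le2$, $\varepsilon>0$ and a sign. With probability tending
to one,
\[
 \Leb\{\theta:\pm\Delta(\theta)\ge2\gamma L\}\le n^{-\gamma^2+\varepsilon}.
\]
\end{proposition}

\begin{proof}
Fix a small $\kappa>0$, and take $\delta$ from
Corollary~\ref{cor:discard}(a) with $A=5$. Put $S=\lceil\eta L\rceil$,
where $0<\eta<\min\{\delta/4,\kappa/C_*,1/4\}$. Let $\mathcal E$ be the
event on which, for both signs $\sigma$, the conclusions of
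Lemma~\ref{lem:real} hold and
$\sup_\theta|\Delta^\sigma_{\rm in}(\theta,S)|\le\kappa L$.
Then $\Pp(\mathcal E)\to1$.

Given $\theta\notin\pi\Z$, let $\theta_0$ be the nearer of $0$ and $\pi$,
and put
\[
 a=\log^+(1/|\theta-\theta_0|_*),\qquad \bar a=\min(a,L).
\]
Let $a'=2a$ if $\theta_0=0$ and $\mu\ne0$, and let $a'=a$ otherwise.
Divide $[S,\ell]$ into the possibly empty intervals
\[
 I_1=[S,\min(a',L)-S],\qquad I_2=[a'+S,L-S],
\]
and the remaining set $J$. Since $|J|\le3S+2\le\delta L$, we have
$|\Delta^\sigma(\theta,J)|\le\kappa L$ outside an event of probability
$n^{-5}$.

If $a'=a$, then $|\Delta^\sigma(\theta,I_1)|\le\bar a/2+\kappa L$ on
$\mathcal E$. In the other case, \eqref{eq:mean} gives
$|H_j|\ge ce^{\min(j,a)-j/2}\ge ce^{S/2}$ on $\Gamma$ for $j\in I_1$.
By \eqref{eq:sup}, $M(X_j)\le L^2$ with overwhelming probability, so
$|F_j/H_j-1|\le1/2$ along this whole part of the ray. Both $1-z$ and
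$1-z^{n+1}$ have positive real part in the disk. Thus
$|\Delta^\sigma(\theta,I_1)|\le3\pi$.

The two pieces $(+,\theta,I_2)$ and $(-,\theta,I_2)$ are separated, by
\eqref{eq:mean} and the bound $|2\theta|_*\ge e^{-a}$. Apply
Proposition~\ref{prop:stable}(a) and (b) to them. On $\mathcal E$, and
outside an event of probability $O(n^{-5})$, we obtain
\[
 |\Delta(\theta)-W_1-W_2|\le\bar a+C\kappa L,
\]
where $C$ is absolute and $W_1,W_2$ are independent copies of $W(|I_2|)$.
Since $|I_2|\le L-\bar a$, Theorem~\ref{thm:ldp} and Lemma~\ref{lem:local}
give $\E e^{\pm\gamma(W_1+W_2)}\le e^{\gamma^2(L-\bar a)+o(L)}$, uniformly
in $\theta$. Therefore
\[
 \Pp\bigl(\mathcal E,\ \pm\Delta(\theta)\ge2\gamma L\bigr)
 \le n^{-\gamma^2+C\kappa}e^{(\gamma-\gamma^2)\bar a}+O(n^{-5})
 \le 2n^{-\gamma^2+C\kappa}e^{a/4}.
\]
The function $e^{a/4}$ is integrable in $\theta$. Fubini's theorem and
Markov's inequality prove the proposition when $C\kappa<\varepsilon$.
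\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
Let $\Theta$ be a compact arc of positive length avoiding $0$ and $\pi$.
Fix $0<\gamma<1$, $\varepsilon>0$ and a sign. With probability tending to
one,
\[
 \Leb\{\theta\in\Theta:\pm\Delta(\theta)\ge(2\gamma-\varepsilon)L\}
 \ge n^{-\gamma^2-\varepsilon}.
\]
\end{proposition}

\begin{proof}
Fix a small $\kappa>0$ and an integer $K\ge4$ with $(C_*+1)/K<\kappa$.
Take $\delta$ from Corollary~\ref{cor:discard}(a) with $A=5$. Put
$S=\lceil\eta L\rceil$, where $0<3K\eta<\min\{\delta,\kappa,1\}$, and
define
\[
 t_i=\lfloor iL/K\rfloor,\qquad I_i=[t_i+S,\ t_{i+1}-S),\qquad 1\le i<K.
\]
The set $J$ of the other indices in $[t_1,\ell]$ has at most $\delta L$
elements, and $\sum_i|I_i|\ge(1-2\kappa)L$.

We use the cutoff $\psi(x)=\min(1,e^{Lx})$, whose logarithm is
$L$-Lipschitz. Let $\widetilde W(I_i)=\sum_{j\in I_i}\tilde\omega(G_j)$,
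and set
\[
 Y(\theta)=\prod_\sigma\prod_{i=1}^{K-1}
 \psi\bigl(\pm\widetilde\Delta^\sigma(\theta,I_i)-\gamma|I_i|\bigr),\qquad
 q_i=\E\psi\bigl(\pm\widetilde W(I_i)-\gamma|I_i|\bigr),\qquad
 Q=\prod_{i=1}^{K-1}q_i^2.
\]
We have $\psi(x)=1$ for $x\ge0$ and $\psi(x)\le\exp(-L^{3/2})$ for
$x\le-\sqrt L$. Hence Theorem~\ref{thm:ldp} and
Proposition~\ref{prop:stable}(b) give
\begin{equation}\label{eq:qi}
 q_i=\exp\bigl(-\gamma^2|I_i|/2+o(L)\bigr)\ge n^{-\gamma^2/(2K)+o(1)}.
\end{equation}
In particular, $Q\ge n^{-\gamma^2+o(1)}$.

For any separated family of pieces with intervals among the $I_i$,
Proposition~\ref{prop:stable}(a) shows that the expected product of their
cutoffs is $1+O(L\epsilon)$ times the product of the corresponding $q_i$,
up to an error $O(n^{-A})$ for every $A$. By \eqref{eq:qi}, the total
relative error is $o(1)$. The pieces at one angle $\theta\in\Theta$ are
separated, so $\E Y(\theta)=(1+o(1))Q$ uniformly on $\Theta$.

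Let $\theta,\theta'\in\Theta$ satisfy $|\theta-\theta'|_*\ge n^{-i/K}$,
where $1\le i<K$. Keep all the pieces at $\theta$, and those at $\theta'$
with intervals $I_{i'}$, $i'\ge i$. They form a separated family, because
$|\theta+\theta'|_*$ is bounded below and
$e^{j'}|\theta-\theta'|_*\ge e^{S-1}$ for $j'\in I_{i'}$. Bounding the
other cutoffs by one, we obtain
\begin{equation}\label{eq:second}
 \E Y(\theta)Y(\theta')\le(1+o(1))\,Q^2\prod_{1\le i'<i}q_{i'}^{-2}.
\end{equation}
For $i=K$, this holds for all pairs of angles, since $Y(\theta')\le1$.

Pairs at distance at least $n^{-1/K}$ thus contribute at most
$(1+o(1))Q^2|\Theta|^2$ to the second moment of $\int_\Theta Y$. For
$2\le i\le K$, the pairs at distance less than $n^{-(i-1)/K}$ have measure
$O(n^{-(i-1)/K})$. By \eqref{eq:qi}, those to which \eqref{eq:second}
applies contribute at most
\[
 Q^2n^{-(1-\gamma^2)(i-1)/K+o(1)}=o(Q^2).
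\]
Chebyshev's inequality gives $\int_\Theta Y\,d\theta\ge Q|\Theta|/2$ with
probability tending to one.

Now remove the angles at which some cutoff has argument below $-\sqrt L$.
They contribute at most $2\pi\exp(-L^{3/2})$ to the integral. Remove also
the angles at which, for some $\sigma$ and $i$,
\[
 |\Delta^\sigma(\theta,J)|>\kappa L\qquad\hbox{or}\qquad
 |\Delta^\sigma(\theta,I_i)-\widetilde\Delta^\sigma(\theta,I_i)|
 >\kappa L/K.
\]
Their expected measure is $O(n^{-5})$, by Corollary~\ref{cor:discard}(a)
and Proposition~\ref{prop:stable}(b). Since $Y\le1$, a set of measure at
least $Q|\Theta|/4$ remains with probability tending to one.
Corollary~\ref{cor:discard}(b) bounds
$|\Delta^\sigma_{\rm in}(\theta,t_1)|$ by $\kappa L$ at all angles
simultaneously. On the remaining set, therefore,
\[
 \pm\Delta(\theta)\ge2\gamma\sum_i|I_i|-C\kappa L\ge(2\gamma-C'\kappa)L,
\]
with absolute constants $C,C'$. Choose $\kappa<\varepsilon/C'$.
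\end{proof}

\subsection{Proof of the discrepancy theorem}

\begin{proof}[Proof of Theorems~\ref{thm:high} and~\ref{thm:disc}]
By \eqref{eq:identity}, the inequality $\pm N_n\ge\gamma L/\pi$ is the
same as $\mp\Delta\ge2\gamma L$. Every arc of positive length contains an
arc of the kind in Proposition~\ref{prop:lower}. Apply that proposition
with a slightly larger parameter, together with
Proposition~\ref{prop:upper}. This gives the exponent $-\gamma^2$.
Letting $\gamma\uparrow1$ gives the lower bound for the supremum.

The function $N_n(\theta)+n\theta/2\pi$ is nondecreasing on $\R$. If
$\pm N_n\ge\gamma L/\pi+1$ at one point, then $\pm N_n\ge\gamma L/\pi$ on
an adjacent arc of length $2\pi/n$. For $1<\gamma\le2$,
Proposition~\ref{prop:upper} excludes this with probability tending to
one. This proves Theorem~\ref{thm:high}. Taking both signs and the whole
circle in that theorem, we obtain Theorem~\ref{thm:disc} from
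\eqref{eq:osc}.
\end{proof}

\subsection{Proof of the central limit theorem}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
We allow the angles $\alpha_i$ to depend on $n$, provided that they
converge to distinct points of $(0,\pi)$. Put $S=\lceil L^{1/3}\rceil$ and
$I=[S,L-S]$. By Corollary~\ref{cor:discard}(b) and \eqref{eq:tail}, the
windings before and after $I$ are $O(S)$ with probability tending to one.
The $2r$ pieces $(\sigma,\alpha_i,I)$ are separated. By
Proposition~\ref{prop:stable}(c), each $\Delta(\alpha_i)$ is therefore a
sum of two copies of $W(|I|)$, up to an error $o(\sqrt L)$ in probability.
All $2r$ copies are independent.

Buckley and Feldheim \cite[Theorems~1 and~3 and Remark~1.3]{BF} prove the
following for a smooth stationary proper Gaussian process with real
correlation $\varrho$ such that $\varrho,\varrho''\in L^2(\R)$. Its
winding over $[0,T]$ is centered and asymptotically normal, with variance
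asymptotic to $T\int_\R\varrho'^2/(1-\varrho^2)$ when this integral is
finite. For $\varrho(s)=1/\cosh(s/2)$, the integral equals one.
Together with \eqref{eq:identity}, this proves the first assertion.

If $\Theta=[\alpha_1,\alpha_2]$, then $Z_n(\Theta)-n'|\Theta|/2\pi$ lies,
up to an error at most one, between
\[
 N_n(\alpha_2-1/n)-N_n(\alpha_1+1/n)\quad\hbox{and}\quad
 N_n(\alpha_2+1/n)-N_n(\alpha_1-1/n).
\]
After division by $\sqrt L/\pi$, both converge in distribution to
$\mathcal N(0,1)$. Since $n-n'$ is bounded in probability, the second
assertion follows.
\end{proof}

\subsection{Rigidity of the arguments}

\begin{corollary}
Order the arguments as $0\le\theta_1\le\cdots\le\theta_{n'}<2\pi$. Then
\[
 \frac n{\log n}\,\min_{\varphi\in\R}\,\max_j
 \left|\theta_j-\varphi-\frac{2\pi j}{n'}\right|\longrightarrow2
 \qquad\hbox{in probability}.
\]
\end{corollary}

\begin{proof}
Up to a common additive constant, $\sup N_n$ is the maximum of
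$j-n'\theta_j/2\pi$ and $\inf N_n$ is the minimum of
$j-1-n'\theta_j/2\pi$. The minimum over $\varphi$ in the statement is thus
$\pi(\sup N_n-\inf N_n-1)/n'$. Apply Theorem~\ref{thm:high}.
\end{proof}

\section*{Statements and declarations}

\noindent\textbf{AI statement.}
This paper, including its proofs, was written by an AI system.

\end{document}
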